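\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,booktabs}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}
\newcommand{\Krejcirik}{Krej\v{c}i\v{r}\'{\i}k}

\begin{document}

\title[The second Robin eigenvalue at fixed perimeter]{From Steklov to infinity: the second Robin eigenvalue at fixed perimeter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The supremum of the second Robin eigenvalue over all planar domains of perimeter $L$ is determined for every real boundary parameter $\alpha$. The disk is the unique maximizer when $\alpha\le-8\pi/L$, and the supremum is infinite when $\alpha>-8\pi/L$. Among convex domains the disk is the unique maximizer for all $\alpha\le-2\pi/L$. Hence the inequalities of Kokarev and, for convex domains, of Weinstock extend in sharp form to the Dirichlet-to-Neumann map of $\Delta-k^2$, for every $k$.
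\end{abstract}

\maketitle

\section{\bf Introduction and results}

Throughout, a \emph{domain} is a bounded, connected, open subset of $\R^2$ with Lipschitz boundary. Its perimeter is the total length of all its boundary components. The Robin problem
\[
-\Delta u=\lambda u\quad\text{in }\Omega,\qquad \frac{\partial u}{\partial\nu}+\alpha u=0\quad\text{on }\partial\Omega,
\]
with $\alpha\in\R$, has eigenvalues $\lambda_1(\Omega;\alpha)<\lambda_2(\Omega;\alpha)\le\cdots\to\infty$. The second eigenvalue vanishes at $\alpha=-\sigma_1(\Omega)$, where $\sigma_1$ is the first positive Steklov eigenvalue.

Freitas and Laugesen \cite{FL21} proved that the disk of radius $R$ maximizes $\lambda_2$ among domains of the same area when $-3/(2R)\le\alpha\le0$, and asked how far past the Steklov value $-1/R$ the disk remains extremal. With the area fixed this can last only for a bounded range of $\alpha$, because annuli eventually do better. We fix the perimeter instead, as Weinstock did for the Steklov problem, and solve the maximization problem for all $\alpha$.

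\begin{thmx}[the supremum of $\lambda_2$ at fixed perimeter]\label{thmA}
Let $D$ be a disk of perimeter $L$.

\textup{(i)} If $\alpha\le-8\pi/L$, then every domain $\Omega$ of perimeter $L$ satisfies
\[
\lambda_2(\Omega;\alpha)\le\lambda_2(D;\alpha),
\]
with equality only when $\Omega$ is a disk.

\textup{(ii)} If $\alpha>-8\pi/L$, then $\lambda_2(\Omega;\alpha)$ is unbounded above on the domains of perimeter $L$.
\end{thmx}

There is no intermediate regime. For $L=2\pi$, the supremum is $+\infty$ for each $\alpha>-4$, while at $\alpha=-4$ it is the eigenvalue of the unit disk, about $-19.2$. The domains in part (ii) have many holes, and for convex domains the disk is extremal on a larger range.

\begin{thmx}[convex domains]\label{thmB}
If $\Omega$ is a convex domain of perimeter $L$ and $\alpha\le-2\pi/L$, then $\lambda_2(\Omega;\alpha)\le\lambda_2(D;\alpha)$, with equality only when $\Omega$ is a disk.
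\end{thmx}

The two constants come from the Steklov problem. Weinstock \cite{W54} showed that $\sigma_1L\le2\pi$ for simply connected domains. Kokarev \cite{K14} showed that $\sigma_1L\le8\pi$ for all planar domains, and Girouard, Karpukhin and Lagac\'e \cite{GKL21} proved by homogenization that
\begin{equation}\label{GKL}
\sup_\Omega\,\sigma_1(\Omega)\,|\partial\Omega|=8\pi .
\end{equation}
These results are the case $k=0$ of a family. For $k\ge0$ let $\sigma_1(\Omega;k)$ be the second lowest eigenvalue of
\[
\Delta u=k^2u\quad\text{in }\Omega,\qquad \frac{\partial u}{\partial\nu}=\sigma u\quad\text{on }\partial\Omega .
\]

\begin{corx}[Kokarev and Weinstock inequalities for every $k$]\label{corC}
Let $k\ge0$. Among domains of perimeter $L$,
\[
\sup_\Omega\sigma_1(\Omega;k)=\max\Big\{\frac{8\pi}{L},\,\sigma_1(D;k)\Big\},
\]
and no domain other than a disk attains the supremum. Among convex domains of perimeter $L$, the disk is the unique maximizer of $\sigma_1(\Omega;k)$.
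\end{corx}

The proof of Theorem~\ref{thmA} begins by passing from $\Omega$ to its convex hull, which is possible because the disk eigenvalue lies below $-\alpha^2$. This step loses perimeter, and so two kinds of trial function are needed.

When the hull is large, we multiply the coordinate functions by a function of the distance to the boundary of the hull. We expand the energy in powers of the disk eigenvalue and control the coefficients by a weighted Wirtinger inequality for the support function. This argument also proves Theorem~\ref{thmB}.

When the hull is small, much of the boundary is hidden inside it. We then cut off a stereographic projection at a circle and continue it with exponential growth. The resulting map has length at least $1$ everywhere, and so it detects the whole boundary.

\subsection*{Earlier work and open problems}

\subsubsection*{First eigenvalue}
With the area fixed, Freitas and \Krejcirik\ \cite{FK15} showed that the disk maximizes $\lambda_1$ for small negative $\alpha$ and fails to do so for large negative $\alpha$. Dai, Sun and Zhang \cite{DSZ26} have located the transition. With the perimeter fixed, the disk is maximal for all $\alpha<0$, by Antunes, Freitas and \Krejcirik\ \cite[Theorem 2]{AFK17}. That theorem was carried to higher dimensions by Bucur, Ferone, Nitsch and Trombetti \cite{BFNT19} for convex sets, and by Zhao \cite{Z26} in general. Theorem~\ref{thmA} is the counterpart of the planar result for the second eigenvalue.

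\subsubsection*{Second eigenvalue}
Besides their theorem on area, Freitas and Laugesen \cite{FL20} proved that the disk maximizes $\lambda_2(\Omega;\alpha)|\Omega|$ among simply connected domains of perimeter $L$ when $|\alpha|\le2\pi/L$. That range stops at the Steklov value, where Theorem~\ref{thmB} starts. At the Steklov value itself, Weinstock's inequality has been extended to higher dimensional convex domains \cite{BFNT21} and outward-minimizing domains \cite{GWZ26}. We know of no earlier theorem giving maximality of the disk for $\lambda_2$, among all domains or all convex domains, on an unbounded interval of negative $\alpha$.

Several ingredients below are classical. Summing over a vector of trial functions goes back to Szeg\H{o} \cite{S54} and Weinberger \cite{W56}, the use of maps to the sphere to Hersch \cite{H70}, and the use of parallel curves to Payne and Weinberger \cite{PW61} among others. Exponential continuation of a radial trial function, and radial estimation of its boundary integral, are ideas from \cite{FL21}.

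\subsubsection*{What remains open}
We expect Theorem~\ref{thmB} to hold for all simply connected domains. By Weinstock's theorem and Theorem~\ref{thmA}, the missing range is $-8\pi/L<\alpha<-2\pi/L$. Our arguments are planar, and they do not determine the threshold for the problem with fixed area.

\subsection*{Notation}
We write $\beta=-\alpha$. For a Lipschitz map $\Phi$ with values in $\R^2$ or $\R^3$, let
\[
E_\Omega[\Phi;k,\beta]=\int_\Omega\big(|\nabla\Phi|^2+k^2|\Phi|^2\big)\,dx-\beta\int_{\partial\Omega}|\Phi|^2\,ds .
\]
Let $u_1>0$ be the first Robin eigenfunction. Applying the variational principle to each component of $\Phi$ gives
\begin{equation}\label{variational}
\big(\lambda_2(\Omega;-\beta)+k^2\big)\int_\Omega|\Phi|^2\,dx\le E_\Omega[\Phi;k,\beta]
\qquad\text{if }\int_\Omega\Phi\,u_1\,dx=0 .
\end{equation}

\section{\bf Boundary integral}

We compare the boundary integral on a domain with that on its convex hull.

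\begin{proposition}\label{hull}
Let $K$ be the convex hull of a domain $\Omega$. If $w\ge0$ is Lipschitz on $\overline K$, then
\[
\int_{\partial K}w\,ds\le\int_{\partial\Omega}w\,ds+\int_{K\setminus\Omega}|\nabla w|\,dx .
\]
In particular $|\partial K|\le|\partial\Omega|$.
\end{proposition}

\begin{proof}
The extreme points of $\overline K$ lie on $\partial\Omega$. Hence $\partial K\setminus\partial\Omega$ is a countable disjoint union of open segments $\Sigma_i$ with endpoints on $\partial\Omega$. For $p\in\Sigma_i$, the line through $p$ perpendicular to $\Sigma_i$ has points of $\Omega$ on both sides, and so it meets the connected set $\Omega$. Follow this line from $p$ to its first point $q(p)$ on $\partial\Omega$. The segment $[p,q(p)]$ avoids $\Omega$, and apart from $p$ it lies in the open set $K$.

These closed segments are pairwise disjoint. Those starting on the same $\Sigma_i$ are parallel. If two of them, starting on $\Sigma_i$ and $\Sigma_j$ with $i\ne j$, were to meet, their union would contain a crosscut of $K$ that avoids $\Omega$ and separates the two endpoints of $\Sigma_i$. That would disconnect $\Omega$.

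Now integrate the inequality $w(p)\le w(q(p))+\int_{[p,q(p)]}|\nabla w|$, valid for almost every $p$, over $\Sigma_i$. The set $q(\Sigma_i)$ is Borel, being the graph of a semicontinuous function, and its orthogonal projection onto $\Sigma_i$ does not increase length. So the first term contributes at most $\int_{q(\Sigma_i)}w\,ds$. The second contributes the integral of $|\nabla w|$ over the region swept out by the segments. The sets $q(\Sigma_i)$ are disjoint subsets of $\partial\Omega\setminus\partial K$, and the swept regions are disjoint subsets of $K\setminus\Omega$. Sum over $i$ and add the integral of $w$ over $\partial K\cap\partial\Omega$.
\end{proof}

Suppose $|\Phi|^2\ge c$ for a constant $c\ge0$. Then $w=|\Phi|^2-c$ satisfies $k|\nabla w|\le|\nabla\Phi|^2+k^2|\Phi|^2$. Thus for $k>0$,
\begin{equation}\label{hullenergy}
\int_{\partial K}(|\Phi|^2-c)\,ds\le\int_{\partial\Omega}(|\Phi|^2-c)\,ds+\frac1k\int_{K\setminus\Omega}\big(|\nabla\Phi|^2+k^2|\Phi|^2\big)\,dx .
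\end{equation}

\section{\bf Moments of inertia}\label{moments}

In this section, integrals with no stated region are over $\theta\in[0,2\pi]$. The main inequality is of Wirtinger type, with the function serving as its own weight.

\begin{proposition}[Weighted Wirtinger inequality]\label{wirtinger}
If $v$ is a $2\pi$-periodic $C^1$ function with minimum $0$ and mean value $m$, then
\[
\int v\,v'^2\ge\int v\,(v-m)^2 .
\]
\end{proposition}

\begin{proof}
Let $H=\max v$ and $a=m-H/2$. Over one period, $v$ travels from $0$ to $H$ and back. Therefore
\begin{align*}
\int\big[v\,v'^2+(H-v)(v-a)^2\big]
&\ge2\int\sqrt{v(H-v)}\,|v-a|\,|v'|\\
&\ge4\int_0^H\sqrt{t(H-t)}\,(t-a)\,dt=\frac\pi2H^2(H-m).
\end{align*}
On the other hand, the cubic and quadratic terms cancel in the polynomial $t(t-m)^2+(H-t)(t-a)^2$. It is thus affine, and its value at $t=m$ is $H^2(H-m)/4$. Hence
\[
\int\big[v(v-m)^2+(H-v)(v-a)^2\big]=\frac\pi2H^2(H-m).
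\]
Subtracting gives the result.
\end{proof}

Let $K$ be a convex domain of perimeter $2\pi$ that contains the origin. In this section we assume that its support function $h(\theta)$ is smooth, with $h+h''>0$. Then $h$ is positive with mean value $1$, the boundary is parametrized by $(h+ih')e^{i\theta}$, and $ds=(h+h'')\,d\theta$. Let $d(x)$ be the distance from $x\in K$ to $\partial K$. Put $f=h-1$ and
\[
F=\int f^2,\qquad \delta=\int(f'^2-f^2),\qquad W=\int h\,(f'^2-f^2).
\]
Integrating by parts, one finds that the area $A$ and the boundary moment $J$ are given by
\begin{equation}\label{AJ}
2A=2\pi-\delta,\qquad J:=\int_{\partial K}|x|^2\,ds=\int(h^3-hh'^2)=2\pi+2F-W .
\end{equation}
Thus $\delta\ge0$ is the isoperimetric deficit.

\begin{lemma}\label{three}
We have $W\ge\delta\min h\ge0$, $\ J\ge2A$, and $\ 2F+\delta\ge2(1-\min h)^2$.
\end{lemma}

\begin{proof}
The first claim is Proposition~\ref{wirtinger} for $v=h-\min h$. The second is known (see \cite{BFNT21}), and can be seen from
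\[
2J=\int h^3+\int_{\partial K}h^2\,ds\ge2\pi+\int_{\partial K}(2h-1)\,ds=4A .
\]
For the third, $f$ vanishes somewhere, and so $2F+\delta=\int(f^2+f'^2)\ge\int|(f^2)'|\ge2\max f^2$.
\end{proof}

Interior moments will be bounded by means of the polynomial
\begin{equation}\label{P}
P(r)=\int\big[(f+r)^3-(f+r)f'^2\big]=2\pi r^3+(2F-\delta)r+\delta-W .
\end{equation}

\begin{proposition}[Parallel curves]\label{parallel}
If $g$ is nonnegative, increasing and $C^1$ on $[0,1]$, then
\begin{equation}\label{steiner}
\int_K|x|^2g(1-d(x))\,dx\le\int_0^1g(r)P(r)\,dr .
\end{equation}
Moreover, the defect $M=\int_0^1P\,dr-\int_K|x|^2\,dx$ in the case $g=1$ satisfies
\begin{equation}\label{Mbound}
M\ge t(\delta-W)-\tfrac12t^2\delta\qquad\text{for }0\le t\le\frac{\delta}{2\pi} .
\end{equation}
\end{proposition}

\begin{proof}
The area of a convex domain is at least half the product of its inradius and perimeter. Hence $d\le A/\pi=1-\delta/(2\pi)$.

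For $0\le r\le1$ put $v=f+r$, and consider the closed curve $\gamma_r=(v+iv')e^{i\theta}$. It is the parallel curve at distance $1-r$ inside $\partial K$, with any cusps and loops retained. By Green's theorem with winding numbers,
\[
U(r):=\int_{\R^2}|x|^2\ind(\gamma_r,x)\,dx=\frac14\int(v^2+v'^2)\,v\,(v+v'')
=\int\Big(\frac{v^4}4-\frac{v^2v'^2}2-\frac{v'^4}{12}\Big).
\]
Thus $U'=P$ and $U(1)=\int_K|x|^2\,dx$, so that $M=-U(0)$.

The winding number is given by the index formula for plane hedgehogs \cite{MM00}, whose proof we recall. For $x$ off the curve, write $\gamma_r-x=(u+iu')e^{i\theta}$, where $u=v-x_1\cos\theta-x_2\sin\theta$. At each zero of $u$, the point $u+iu'$ crosses the imaginary axis clockwise. Hence
\[
\ind(\gamma_r,x)=1-\tfrac12\,\#\{\text{zeros of }u\}.
\]
The mean value of $u$ is $r\ge0$. So either $u$ has zeros and the index is at most $0$, or else $u>0$ everywhere and the index is $1$. The latter means that $x\in K$ and $d(x)>1-r$. Therefore
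\begin{equation}\label{Ubound}
U(r)\le\int_{\{d>1-r\}}|x|^2\,dx,\qquad\text{that is,}\qquad\int_{\{d\le1-r\}}|x|^2\,dx\le\int_r^1P .
\end{equation}
Writing $g(1-d)=g(0)+\int_0^{1-d}g'(r)\,dr$ and using Fubini's theorem gives \eqref{steiner}.

If $t\le\delta/(2\pi)$, the set $\{d>1-t\}$ is empty. Then \eqref{Ubound} gives $U(t)\le0$, which means $M\ge\int_0^tP\,dr$. Now \eqref{Mbound} follows from \eqref{P}.
\end{proof}

\section{\bf The second eigenvalue of the disk}

Let $I_1$ be the modified Bessel function, and put $S(x)=I_1'(x)/I_1(x)$ for $x>0$. The following facts are standard; see \cite[Section 5 and Appendix A]{FL21}. The function $xS(x)$ increases strictly from $1$ to $\infty$. For the disk $D_R$ of radius $R$, the eigenvalue $\lambda_2(D_R;-\beta)$ vanishes when $\beta R=1$ and is negative when $\beta R>1$. For $k>0$,
\begin{equation}\label{disk}
\lambda_2(D_R;-\beta)=-k^2\quad\Longleftrightarrow\quad\beta=kS(kR).
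\end{equation}
The function $S$ is not monotonic. This is the reason that large and small convex hulls are treated separately.

\begin{proposition}\label{bessel}
$S(x)<1$ for all $x\ge2.4$. If $RS(R)\ge4$, then $R>2.4$, $S(R)>0.912$, and $S(x)\le S(R)$ for $2.4\le x\le R$.
\end{proposition}

\begin{proof}
Lemma~\ref{values} in the appendix gives
\[
2.4\,S(2.4)>2,\qquad S(2.4)<0.912<S(4.38),\qquad 4.38\,S(4.38)<4 .
\]
Bessel's equation yields $S'=1+x^{-2}-S/x-S^2$, and so $S''=(xS-2)/x^3$ at any critical point. This is positive for $x\ge2.4$. Hence $S$ has no local maximum there, and
\[
S(x)<\max\{S(2.4),S(y)\}\qquad\text{for }2.4<x<y .
\]
Since $S(4.38)>S(2.4)$, it follows that $S$ is strictly increasing on $[4.38,\infty)$. Also $S\to1$ at infinity, and so $S<1$ on $[2.4,\infty)$. Finally, $RS(R)\ge4$ forces $R>4.38$, which gives the other claims.
\end{proof}

\section{\bf Trial functions from parallel curves}

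Let $G(z)=2I_1(z)/z=1+z^2/8+z^4/192+z^6/9216+\cdots$. Its square is
\[
G(z)^2=\sum_{j=0}^\infty c_jz^{2j},\qquad c_0=1,\quad c_1=\frac14,\quad c_2=\frac5{192},\quad c_3=\frac7{4608},
\]
and all the $c_j$ are positive.

\begin{proposition}\label{convexenergy}
Let $K$ be a convex domain of perimeter $2\pi R$ containing the origin, let $d$ be the distance to $\partial K$, and let $k>0$. The map
\[
\Phi(x)=G\big(k(R-d(x))\big)\,x
\]
satisfies $E_K[\Phi;k,kS(kR)]\le0$, with strict inequality unless $K$ is a disk.
\end{proposition}

The origin may be anywhere in $K$. This matters because the orthogonality condition will give no further control over its position.

\begin{proof}
By scaling we may take $R=1$. Write $E$ for the energy, and put $g(r)=G(kr)$ and $\beta=kS(k)$.

\smallskip
Step 1. Since $rg(r)$ is a multiple of $I_1(kr)$, we have $g''+3g'/r=k^2g$ and $\beta=1+g'(1)/g(1)$. Hence
\begin{gather*}
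g'^2+k^2g^2=\frac12(g^2)''+\frac3{2r}(g^2)'=\sum_{j\ge1}2j(j+1)c_jk^{2j}r^{2j-2},\\
\beta g(1)^2=\sum_{j\ge0}(j+1)c_jk^{2j}.
\end{gather*}
For $\varphi=g(1-d)$ we have $|\nabla(\varphi x)|^2=|x|^2|\nabla\varphi|^2+\dv(\varphi^2x)$, and $|\nabla d|=1$ almost everywhere. Thus
\begin{equation}\label{Eformula}
E=\int_K|x|^2\,(g'^2+k^2g^2)(1-d)\,dx+g(1)^2(2A-\beta J)=\sum_{j\ge0}c_jk^{2j}E_j,
\end{equation}
where $E_0=2A-J$ and
\[
E_j=2j(j+1)\int_K|x|^2(1-d)^{2j-2}\,dx+2A-(j+1)J,\qquad j\ge1 .
\]
We will show that
\begin{equation}\label{goal}
E\le-\tfrac27c_4k^8\,(2\pi-2A).
\end{equation}
The proposition then follows from the isoperimetric inequality. By \eqref{Eformula}, both sides of \eqref{goal} are continuous under Hausdorff convergence of convex domains. So we may assume $K$ is smooth and positively curved, and use the notation of Section~\ref{moments}.

\smallskip
Step 2. Formula \eqref{AJ} gives $-E_0=2F+\delta-W$. For $j\ge1$, insert \eqref{AJ}, \eqref{P} and \eqref{steiner} into the definition of $E_j$. The terms involving $\pi$ and $F$ cancel, leaving
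\[
-E_1=4M+2W-\delta,\qquad -E_j\ge\frac{(j+1)W+(j-2)\delta}{2j-1}\quad(j\ge2).
\]
Since $W\ge0$, every $E_j$ with $j\ge2$ is nonpositive, and $E_3\le-\delta/5$ and $E_4\le-2\delta/7$. Hence \eqref{goal} will follow once we prove that
\[
T:=(2F+\delta-W)+k^2\Big(M+\frac W2-\frac\delta4\Big)+\gamma k^6\delta\ \ge\ 0,\qquad\gamma=\frac{c_3}5=\frac7{23040} .
\]

\smallskip
Step 3. We know that $M\ge0$, and that $2F+\delta-W=J-2A\ge0$ by Lemma~\ref{three}. So $T\ge0$ if $W\ge\delta/2$. If $k\le2$, then
\[
T\ge\Big(1-\frac{k^2}4\Big)(2F+\delta-W)+\frac{k^2}4(2F+W)\ge0 .
\]

Suppose now that $k>2$ and $W<\delta/2$. Put $Y=\delta-W$, so that $\delta/2<Y\le\delta$, and let $t=\min\{1/2,\delta/(2\pi)\}$. Lemma~\ref{three} and \eqref{Mbound} give
\[
2F+\delta\ge2(1-W/\delta)^2\ge Y/\delta,\qquad M\ge(t-t^2)Y .
\]
Using also $W\le k^2W/4$, we obtain
\[
T\ge2F+\delta+k^2\Big(M-\frac Y4\Big)+\gamma k^6\delta\ge Y\Big[\frac1\delta+\gamma k^6-k^2\Big(\frac12-t\Big)^2\Big].
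\]
If $t=1/2$ we are done. Otherwise $\delta=2\pi t$, and the inequality of arithmetic and geometric means gives
\[
\frac1\delta+\gamma k^6=\frac1{4\pi t}+\frac1{4\pi t}+\gamma k^6\ge k^2\Big(\frac{27\gamma}{16\pi^2t^2}\Big)^{1/3}.
\]
The right side exceeds $k^2(\frac12-t)^2$, because
\[
t^2\Big(\frac12-t\Big)^6\le\Big(\frac{27}{4096}\Big)^2<5\cdot10^{-5}<\frac{27\gamma}{16\pi^2} .\qedhere
\]
\end{proof}

\section{\bf Trial functions from spherical caps}

In this section $r=|x|$ and $b=0.912$. For $0<a\le1$ define $\Psi_a:\R^2\to\R^3$ by
\[
\Psi_a(x)=e^{(r-a)_+}\Big(\sin\vartheta(r)\,\frac xr,\ \cos\vartheta(r)\Big),\qquad
\vartheta(r)=2\arctan\Big(\frac{\sqrt{2-a^2}}{a^2}\min\{r,a\}\Big).
\]
This map is locally Lipschitz and $|\Psi_a|\ge1$. It sends the disk $\{r\le a\}$ conformally onto a cap of the unit sphere, with
\[
\cos\vartheta(a)=a^2-1,\qquad\sin^2\vartheta(a)=a^2(2-a^2).
\]
The cap is a hemisphere when $a=1$, and fills the sphere as $a\to0$.

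\begin{proposition}[Center of mass]\label{center}
Let $\Omega$ be a domain, and let $\mu$ be either the measure $u_1\,dx$ on $\Omega$ or arclength on $\partial\Omega$. There are $a\in(0,1]$ and a point $y$ in the convex hull of $\Omega$ such that $\int\Psi_a(x-y)\,d\mu(x)=0$.
\end{proposition}

\begin{proof}
The integral is continuous in $(y,a)$. Choose $C$ with $\overline\Omega\subset(-C,C)^2$. For $i=1,2$, the $i$th component is positive when $y_i=-C$ and negative when $y_i=C$. The third component is nonnegative when $a=1$.

For $a\le1/2$, the third component of $\Psi_a$ is at most $-3/4$ on $\{r\ge a\}$ and at most $1$ elsewhere. The $\mu$-measure of a disk of radius $a$ tends to $0$ with $a$, uniformly in its center. So for some small $a_0$, the third component of the integral is negative for all $y$. The Poincar\'e--Miranda theorem now gives a zero in $[-C,C]^2\times[a_0,1]$.

The first two components say that $y$ is the barycenter of $\mu$ with respect to an almost everywhere positive weight. Since $\mu$ is not supported on a line, $y$ lies in the open convex hull.
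\end{proof}

\begin{proposition}\label{capenergy}
Let $\Omega$ be a domain whose convex hull $K$ contains the origin and has perimeter at most $4.8\pi$. Then for each $a\in(0,1]$,
\begin{equation}\label{capineq}
\int_\Omega\big(|\nabla\Psi_a|^2+|\Psi_a|^2\big)\,dx-b\int_{\partial\Omega}\big(|\Psi_a|^2-1\big)\,ds<8\pi .
\end{equation}
\end{proposition}

\begin{proof}
Since $b<1$, inequality \eqref{hullenergy} with $k=c=1$ reduces the problem to $\Omega=K$. Put $N(r)=|\Psi_a|^2=e^{2(r-a)_+}$. Let $2\pi Q(r)$ denote the left side of \eqref{capineq} for the disk of radius $r$ centered at the origin.

\smallskip
Step 1. We show that $Q(r)<4$ for $0\le r\le3.5$.

On $[0,a]$ the function $Q$ is increasing. The Dirichlet energy of a conformal map is twice the area of its image, and so
\[
Q(a)=2\big(1-\cos\vartheta(a)\big)+\frac{a^2}2=4-\frac32a^2 .
\]
For $r>a$ we have $|\nabla\Psi_a|^2+|\Psi_a|^2=N\,(2+r^{-2}\sin^2\vartheta(a))$. Since $2-2b=0.176$,
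\[
q(r):=Q'(r)=N(r)\psi(r)+b,\qquad\psi(r)=\frac{a^2(2-a^2)}r+0.176\,r-b .
\]
In particular $q(a+)=a(2.176-a^2)>0$. Regarded as a function of $N$, the quantity $q$ is convex. Indeed $dq/dN=\psi+\psi'/2$, and
\[
\Big(\psi+\frac{\psi'}2\Big)'=0.176-a^2(2-a^2)\frac{r-1}{r^3}\ge0.176-\frac4{27}>0 .
\]
Also $\psi(3.5)<-0.01$ and $N(3.5)\ge e^5>100$, so that $q(3.5)<0$.

Lemma~\ref{elementary} in the appendix supplies $\tau\in(0,1.4]$ such that
\[
q(a+\tau)\le0\qquad\text{and}\qquad q(a+)\Big(\frac\tau2+\frac{\tau^2}6\Big)<\frac32a^2 .
\]
By convexity, $q\le0$ on $[a+\tau,3.5]$, while on $[a,a+\tau]$ it lies below its chord in the variable $N$. Hence for $a\le r\le3.5$,
\[
Q(r)-Q(a)\le q(a+)\int_0^\tau\frac{e^{2\tau}-e^{2t}}{e^{2\tau}-1}\,dt=q(a+)\,\frac{\tau+\tau\coth\tau-1}2<\frac32a^2,
\]
where we used $\tau\coth\tau\le1+\tau^2/3$. Thus $Q(r)<4$.

\smallskip
Step 2. On $\overline K$ we have $r\le|\partial K|/2<7.6$. Put $u(r)=\big(\sqrt{N(r)}-\sqrt{N(3.5)}\big)_+$. We claim that
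\begin{equation}\label{Qbound}
Q(r)<4+0.06\,r\,u(r)^2\qquad\text{for }0\le r\le7.6 .
\end{equation}
By Step 1 we need only consider $r=3.5+t$ with $t>0$. From $q(3.5)<0$ we get $b/N(r)\le-\psi(3.5)$, and so
\[
q(r)\le N(r)\big(\psi(r)-\psi(3.5)\big)\le0.176\,tN(r).
\]
Meanwhile $(u^2)'=2N(1-e^{-t})\ge2Nt/(1+t)$, and $1+t\le0.68\,r$ when $r\le7.6$. Hence $q\le0.06\,r\,(u^2)'\le0.06\,(ru^2)'$. Integrating from $3.5$ proves \eqref{Qbound}.

\smallskip
Step 3. Parametrize $\partial K$ by arclength, with a dot denoting $d/ds$. The polar angle $\theta$ increases along $\partial K$, and $r\,d\theta=\sqrt{1-\dot r^2}\,ds$. Therefore the left side of \eqref{capineq} equals
\[
\int_{\partial K}Q(r)\,d\theta-b\int_{\partial K}(N-1)\big(1-\sqrt{1-\dot r^2}\big)\,ds .
\]
Where $r>3.5$ we have $\dot u^2=N\dot r^2$ and $b(N-1)/2\ge0.45N$. By \eqref{Qbound}, the last display is strictly less than
\[
8\pi+\int_{\partial K\cap\{r>3.5\}}\big(0.06\,u^2-0.45\,\dot u^2\big)\,ds .
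\]

An arc of $\partial K\cap\{r\ge3.5\}$ that subtends an angle at most $\pi$ bounds a convex subset of $K$ together with its two radii. So its length is at most $4.8\pi-7<8.1$. As $3.5\pi>8.1$, no such arc can subtend the angle $\pi$. Thus each component of $\partial K\cap\{r>3.5\}$ is an arc of length less than $8.1$, and $u$ vanishes at its ends. Wirtinger's inequality on each arc gives $\int\dot u^2\ge(\pi/8.1)^2\int u^2\ge0.15\int u^2$. Hence the last integral is nonpositive.
\end{proof}

\section{\bf Proof of Theorem~\ref{thmA} when $\alpha\le-8\pi/L$, and proof of Theorem~\ref{thmB}}

Let $K$ be the convex hull of $\Omega$, and write its perimeter as $2\pi R_K$.

\begin{lemma}\label{largehull}
Let $k>0$ and $\beta\ge kS(kR_K)$. Suppose that either $\Omega$ is convex or $\beta<k$. Then $\lambda_2(\Omega;-\beta)\le-k^2$, with strict inequality unless $\Omega$ is a disk.
\end{lemma}

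\begin{proof}
Let $d$ be the distance to $\partial K$, and put $\varphi=G(k(R_K-d))>0$. The barycenter of the measure $\varphi u_1\,dx$ on $\Omega$ lies in $K$. Take it as the origin. Then $\Phi=\varphi x$ is orthogonal to $u_1$. Inequality \eqref{hullenergy} with $c=0$ gives
\[
E_\Omega[\Phi;k,\beta]\le E_K[\Phi;k,\beta]-\Big(1-\frac\beta k\Big)\int_{K\setminus\Omega}\big(|\nabla\Phi|^2+k^2|\Phi|^2\big)\,dx .
\]
The subtracted term is nonnegative under either hypothesis. Further,
\[
E_K[\Phi;k,\beta]\le E_K[\Phi;k,kS(kR_K)]\le0
\]
by Proposition~\ref{convexenergy}. The inequality now follows from \eqref{variational}.

If equality holds, then $K$ is a disk and $K\setminus\Omega$ has measure zero. Since $\Omega$ is Lipschitz, it then has no boundary point in $K$, and so $\Omega=K$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thmA}\textup{(i)}}
Write $L=2\pi R$. The hypothesis says that $\beta R\ge4$, and so $\lambda_2(D;-\beta)<0$. The relation $\lambda_2(t\Omega;\alpha/t)=t^{-2}\lambda_2(\Omega;\alpha)$ lets us rescale so that $\lambda_2(D;-\beta)=-1$, without changing $\beta R$. Then $\beta=S(R)$ by \eqref{disk}, and Proposition~\ref{bessel} gives
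\[
b=0.912<\beta<1 .
\]
Also $R_K\le R$, by Proposition~\ref{hull}.

\smallskip
Case 1: $R_K\ge2.4$. Proposition~\ref{bessel} gives $S(R_K)\le\beta$. By Lemma~\ref{largehull} with $k=1$, we have $\lambda_2(\Omega;-\beta)\le-1$, with equality only for a disk.

\smallskip
Case 2: $R_K<2.4$. By Proposition~\ref{center} we may translate $\Omega$ and choose $a$ so that $0\in K$ and $\Psi_a$ is orthogonal to $u_1$. Since $|\Psi_a|\ge1$ and $\beta>b$, Proposition~\ref{capenergy} yields
\begin{align*}
E_\Omega[\Psi_a;1,\beta]&\le\int_\Omega\big(|\nabla\Psi_a|^2+|\Psi_a|^2\big)\,dx-b\int_{\partial\Omega}\big(|\Psi_a|^2-1\big)\,ds-\beta L\\
&<8\pi-\beta L\le0 .
\end{align*}
Hence $\lambda_2(\Omega;-\beta)<-1$ by \eqref{variational}. \qed

\subsection*{Proof of Theorem~\ref{thmB}}
Here $K=\Omega$ and $R_K=R=L/(2\pi)$. If $\beta R>1$, then $\lambda_2(D;-\beta)=-k^2$ with $k>0$ and $\beta=kS(kR)$, and Lemma~\ref{largehull} applies. The endpoint $\beta R=1$ is Weinstock's theorem, that $\sigma_1(\Omega)\le1/R$ with equality only for a disk; see \cite{W54}, and \cite{FL20} for Lipschitz domains. \qed

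\section{\bf Proof of Theorem~\ref{thmA} when $\alpha>-8\pi/L$, and proof of Corollary~\ref{corC}}

We first show that a domain which nearly attains \eqref{GKL} has small area compared with the square of its perimeter.

\begin{lemma}\label{kokarev}
Every domain satisfies $\sigma_1(\Omega)|\partial\Omega|+\sigma_1(\Omega)^2|\Omega|<8\pi$.
\end{lemma}

\begin{proof}
Rescale so that $\sigma_1=1$. Then $\lambda_2(\Omega;-\beta)\ge0$ for all $\beta\le1$. If $R_K\ge2.4$ then $S(R_K)<1$, and Lemma~\ref{largehull} with $k=1$ and $\beta=S(R_K)$ gives a contradiction. So $R_K<2.4$.

By Proposition~\ref{center} we may assume that $0\in K$ and that $\Psi_a$ has mean zero on $\partial\Omega$. Then $\int_{\partial\Omega}|\Psi_a|^2\,ds\le\int_\Omega|\nabla\Psi_a|^2\,dx$, because $\sigma_1=1$. Using $|\Psi_a|\ge1$, $b<1$ and Proposition~\ref{capenergy}, we find
\[
|\partial\Omega|+|\Omega|\le\int_\Omega\big(|\nabla\Psi_a|^2+|\Psi_a|^2\big)\,dx-\int_{\partial\Omega}\big(|\Psi_a|^2-1\big)\,ds<8\pi .\qedhere
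\]
\end{proof}

\subsection*{Proof of Theorem~\ref{thmA}\textup{(ii)}}
The eigenvalues increase with $\alpha$, and so we may assume $0<\beta<8\pi/L$. By \eqref{GKL} there are domains $\Omega_j$ of perimeter $L$ with $s_j:=\sigma_1(\Omega_j)\to8\pi/L$. Lemma~\ref{kokarev} shows that $\e_j:=\sqrt{|\Omega_j|/(4\pi)}\to0$.

Let $u\in H^1(\Omega_j)$ have mean zero on the boundary, so that $s_j\int_{\partial\Omega_j}u^2\le\int_{\Omega_j}|\nabla u|^2$. Apply the Cauchy--Schwarz inequality and the Sobolev inequality $\|v\|_{L^2}\le(4\pi)^{-1/2}|Dv|(\R^2)$ to the function $v=u^2$, extended by zero. We get
\begin{align*}
\int_{\Omega_j}u^2\,dx&\le\e_j\Big(2\int_{\Omega_j}|u||\nabla u|\,dx+\int_{\partial\Omega_j}u^2\,ds\Big)\\
&\le\frac12\int_{\Omega_j}u^2\,dx+\Big(2\e_j^2+\frac{\e_j}{s_j}\Big)\int_{\Omega_j}|\nabla u|^2\,dx .
\end{align*}
Such functions form a subspace of codimension one. For large $j$ we have $s_j>\beta$, and the max-min principle gives
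\[
\lambda_2(\Omega_j;-\beta)\ge\frac{1-\beta/s_j}{4\e_j^2+2\e_j/s_j} .
\]
The right side tends to infinity. \qed

\subsection*{Proof of Corollary~\ref{corC}}
The inequalities $\sigma_1(\Omega;k)\le\beta$ and $\lambda_2(\Omega;-\beta)\le-k^2$ are equivalent, since each says that the scalar form $E_\Omega[\,\cdot\,;k,\beta]$ is nonpositive on some two dimensional subspace of $H^1(\Omega)$. The same is true with strict inequalities.

Take $\beta=\max\{8\pi/L,\sigma_1(D;k)\}$. If $\Omega$ is not a disk, then Theorem~\ref{thmA} gives
\[
\lambda_2(\Omega;-\beta)<\lambda_2(D;-\beta)\le-k^2,
\]
and hence $\sigma_1(\Omega;k)<\beta$. So the supremum is at most $\beta$. It is at least $\sigma_1(D;k)$, and it is at least $8\pi/L$ by \eqref{GKL}, because $\sigma_1(\Omega;k)\ge\sigma_1(\Omega)$.

For convex domains, take $\beta=\sigma_1(D;k)\ge2\pi/L$ and use Theorem~\ref{thmB} in the same way. \qed

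\appendix
\section{\bf Numerical facts}

\begin{lemma}\label{values}
$2.16<2.4\,S(2.4)<2.186$ and $3.995<4.38\,S(4.38)<3.997$.
\end{lemma}

\begin{proof}
The recurrences $xI_1'=I_1+xI_2$ and $xI_{n-1}=2nI_n+xI_{n+1}$ give
\[
xS(x)=1+\cfrac{x^2}{4+\cfrac{x^2}{6+\cfrac{x^2}{8+\cdots}}}\ .
\]
All the remainders are positive, and so successive truncations lie on opposite sides of the true value. For $x=2.4$, stopping at the denominators $6$ and $8$ gives $2.1612\ldots$ and $2.1858\ldots$. For $x=4.38$, stopping at $12$ and $14$ gives $3.9966\ldots$ and $3.9959\ldots$.
\end{proof}

\begin{lemma}\label{elementary}
For each $a\in(0,1]$ there is $\tau\in(0,1.4]$ such that
\[
\frac{a^2(2-a^2)}{a+\tau}+0.176\,(a+\tau)\le0.912\,(1-e^{-2\tau}),\qquad
a(2.176-a^2)\Big(\frac\tau2+\frac{\tau^2}6\Big)<\frac32a^2 .
\]
\end{lemma}

\begin{proof}
Take $\tau=ma$, with $m$ as in the table below. The two inequalities become $\eta(a)\ge0$ and $p(a)<3$, where
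\[
\eta(a)=0.912\,\frac{1-e^{-2ma}}a-\frac{2-a^2}{1+m}-0.176\,(1+m),\qquad
p(a)=m\,(2.176-a^2)\Big(1+\frac{ma}3\Big).
\]
\begin{center}
\begin{tabular}{ccccc}
\toprule
range of $a$&$m$&$a_*$&$\eta(a_*)$&$\eta'(a_*)$\\
\midrule
$(0,0.7]$&$5/4$&$0.7$&$0.0093\ldots$&$-0.349\ldots$\\
$(0.7,0.8]$&$4/3$&$0.8$&$0.0114\ldots$&$-0.210\ldots$\\
$(0.8,1]$&$7/5$&$0.9$&$0.0135\ldots$&$-0.057\ldots$\\
\bottomrule
\end{tabular}
\end{center}
\smallskip
For fixed $m$ the function $\eta$ is convex, since $(1-e^{-2ma})/a=\int_0^{2m}e^{-at}\,dt$. In each row, the tangent line to $\eta$ at $a_*$ is positive on the stated range. Hence $\eta>0$ there.

In the first row, $p(a)\le\frac54(2.176+0.91a-a^2)<2.98$. In the other two rows $p$ is decreasing, because $p'(a)/m=-2a+m(2.176-3a^2)/3<0$ for $a\ge0.7$. Its values at the left endpoints are $2.947\ldots$ and $2.953\ldots$.
\end{proof}

\end{document}
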